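\documentclass[10pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\title{On a Wiener test for the minimal surface equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\Real{\mathbb{R}}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}

\begin{document}
\maketitle

\begin{abstract}
In 1968, Jenkins and Serrin proved that the Dirichlet problem for the minimal surface equation in a smooth bounded domain is solvable for all continuous data exactly when the boundary has nonnegative mean curvature. In other domains the problem still has generalized solutions, and a boundary point is called regular if they always attain their data there. We determine the regular points of every bounded, finitely connected planar domain, without assuming any smoothness of its boundary. A point $P$ is irregular if and only if, near $P$, the rest of the complement lies strictly on one side of a line through $P$ and the distances $d_j$ from this line to the parts of the complement in the dyadic annuli about $P$ satisfy $\sum 2^{-j}\log(1/d_j)<\infty$. In every dimension, we find the sharp rate at which negative mean curvature must vanish at $P$ in order that $P$ be regular; it is given by a logarithmic integral.
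\end{abstract}
\vspace{2mm}

\noindent keywords: Minimal surface equation, regular boundary point, Wiener criterion.

\noindent 2020 MSC: Primary 35J93, 35J67 (Secondary 49Q05, 53A10)
\vspace{3mm}

\section{Introduction}

Let $\Omega\subset\Real^n$, $n\ge2$, be a bounded open set, let $K=\Real^n\setminus\Omega$ and let $\phi\in C^0(\partial\Omega)$. We are concerned with the Dirichlet problem
\begin{eqnarray}
\label{MSE}
Qf\equiv{\rm div}(Tf) & = & 0 \qquad {\rm in}\ \Omega,\\
\label{BC}
f & = & \phi \qquad {\rm on}\ \partial\Omega,
\end{eqnarray}
where $Tf=\nabla f/\sqrt{1+|\nabla f|^2}$. If $\partial\Omega$ is $C^2$, a classical solution exists for every $\phi$ if and only if the mean curvature $\Lambda$ of $\partial\Omega$ is nonnegative (\cite{JS}; see \cite{Finn,Nitsche} for $n=2$). Here $\Lambda$ is the sum of the principal curvatures, and is nonnegative for convex domains. Perron's method produces a solution of (\ref{MSE}) in any $\Omega$. When $\partial\Omega$ is Lipschitz, so does the minimization of
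\begin{equation}
\label{J}
J(u)=\int_\Omega\sqrt{1+|Du|^2}+\int_{\partial\Omega}|u-\phi|\,d{\cal H}^{n-1},\qquad u\in BV(\Omega).
\end{equation}
These solutions may violate (\ref{BC}).

We treat both constructions at once. A {\em solution} is a $C^2$ function with $Qf=0$. A {\em subsolution} is a locally Lipschitz function $v$ with $Qv\ge0$ in the sense of distributions, and a {\em supersolution} is the negative of a subsolution. An {\em upper function} for $\phi$ is a bounded supersolution $w$ in $\Omega$ with $\liminf_{x\to y}w(x)\ge\phi(y)$ for every $y\in\partial\Omega$; {\em lower functions} are defined symmetrically. A {\em generalized solution} of (\ref{MSE})--(\ref{BC}) is a solution in $\Omega$ which lies above all lower functions and below all upper functions. Perron solutions and minimizers of $J$ have this property (Lemma \ref{General}). A point $P\in\partial\Omega$ is {\em regular} if $f(x)\to\phi(P)$ as $x\to P$ for every $\phi\in C^0(\partial\Omega)$ and every generalized solution $f$.

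Which boundary points are regular? For Laplace's equation the answer is Wiener's test (\cite{Wiener}), and there is a similar test for the $p$-Laplace equation (\cite{Mazya,KM}). For (\ref{MSE}), the minimizer of $J$ attains its data at $P$ if $\Lambda\ge0$ in a whole neighborhood of $P$ (\cite{Miranda}; \cite{Giusti}, Theorem 15.9), while the classical nonexistence arguments show that $P$ is irregular if $\Lambda(P)<0$ (\cite{Finn,JS,Serrin}). Where $\partial\Omega$ is smooth and $\Lambda<0$, the minimizer with Lipschitz data is still continuous up to the boundary (\cite{Simon76}), but it can be discontinuous at a nonconvex corner (\cite{LM}). Zeros of $\Lambda$ were studied by Simon \cite{Simon82} and Williams \cite{Williams}, who constructed minimizers with discontinuous traces. Recently De Lellis, De Philippis and Figalli \cite{DDF} described the trace when $n=2$ and both $\partial\Omega$ and $\phi$ are real analytic; in particular, the data are then attained at inflection points. As far as we know, no necessary and sufficient geometric condition for regularity has been found, even for planar domains bounded by a $C^\infty$ curve.

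Let $n=2$, $P\in\partial\Omega$ and $A_j=\{x:2^{-j-1}\le|x-P|\le2^{-j}\}$. For each unit vector $\nu$, set
\begin{equation}
\label{W}
d_j(\nu)=\min_{x\in K\cap A_j}(P-x)\cdot\nu,\qquad
W(\nu)=\sum_{j=1}^\infty\min\Big\{1,\ 2^{-j}\log\frac1{d_j(\nu)}\Big\}.
\end{equation}
We put $d_j(\nu)=1$ if $K\cap A_j=\emptyset$, and $\log(1/d)=+\infty$ if $d\le0$. Our main result is

\begin{thm}
\label{Main}
Let $\Omega\subset\Real^2$ be a bounded open set and $P\in\partial\Omega$. Assume that some open disk centered at $P$ contains no component of $K$. Then the following are equivalent:
\begin{itemize}
\item[(i)] $P$ is regular;
\item[(ii)] some solution of (\ref{MSE}) in $\Omega$ tends to $+\infty$ at $P$;
\item[(iii)] $W(\nu)=\infty$ for every unit vector $\nu$.
\end{itemize}
If (iii) fails, there exists $\phi\in C^\infty(\Real^2)$ for which no generalized solution tends to $\phi(P)$ at $P$.
\end{thm}

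The hypothesis on $K$ is used only to show that (iii) implies (i). It holds at each nonisolated boundary point of a finitely connected domain, and (iii) fails at isolated points. Thus the test applies to every boundary point of every bounded, finitely connected planar domain, whether or not the boundary is locally connected. On concave arcs it takes a simple form.

\begin{cor}
\label{Concave}
Suppose that $\Omega=\{x_2>g(x_1)\}$ near $P=(0,0)$, where $g$ is concave on $[-\delta,\delta]$ and $g\le g(0)=0$. Then $P$ is regular if and only if $g$ is differentiable at $0$ and
\[
\int_{-\delta}^{\delta}\log|g(t)|\,dt=-\infty.
\]
\end{cor}

The same integral gives a pointwise form of the Jenkins--Serrin theorem in all dimensions.

\begin{thm}
\label{Higher}
Let $n\ge2$ and let $\Gamma$ be a $C^2$ hypersurface through $P\in\partial\Omega$. Let $G$ be one of the two open sides of $\Gamma$ near $P$, and let $\Lambda$ be the mean curvature of $\Gamma$ as the boundary of $G$. Let $\omega:(0,1]\to(0,1]$ be nondecreasing.
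\begin{itemize}
\item[(a)] Suppose that, near $P$, $G\subset\Omega$ and $\Lambda(x)\le-\omega(|x-P|)$ on $\Gamma\setminus\{P\}$. If $\int_0^1\log\omega(t)\,dt>-\infty$, then every solution of (\ref{MSE}) in $\Omega$ is bounded in $G$ near $P$, and there exists $\phi\in C^\infty(\Real^n)$ for which no generalized solution tends to $\phi(P)$ at $P$.
\item[(b)] Suppose that, near $P$, $\Omega\subset G$ and $\Lambda(x)\ge-\omega(|x-P|)$ on $\Gamma\setminus\{P\}$. If $\int_0^1\log\omega(t)\,dt=-\infty$, then $P$ is regular.
\end{itemize}
\end{thm}

For example, write $x=(x',x_n)$ and let $\Omega=\{x_n>-\exp(-|x'|^{-\alpha})\}$ near the origin, with $\alpha>0$. The origin is regular if and only if $\alpha\ge1$. All of these boundaries are $C^\infty$, are strictly concave near the origin and have the same Taylor series there.

The proofs use comparison functions, and some of the devices are borrowed. Barriers which become vertical along a concave boundary are classical (\cite{Finn,Serrin}). Two surfaces of revolution whose necks bound a lens, as in our Lemma \ref{Floor}, are used in \cite{LM}. Nearly vertical minimal surfaces are written as graphs over a vertical plane in \cite{Lin,DDF}. A logarithmic integral and an iteration over shrinking cylinders appear in the work of Marcus and Shishkov \cite{MS} on semilinear equations with fading absorption.

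From now on $P$ is the origin, $B_\rho$ is the open ball of radius $\rho$ centered at $P$, and $R$ is fixed with $\overline\Omega\subset B_R$. We use the following standard facts without comment (see \cite{GT}, Chapters 10, 14 and 16). If $v$ is a subsolution and $w$ is a supersolution in a bounded open set $D$, and $\limsup(v-w)\le0$ at each point of $\partial D$, then $v\le w$ in $D$. The maximum of two subsolutions is a subsolution. In a ball, the Dirichlet problem with smooth data has a solution which is smooth up to the boundary. A locally bounded sequence of solutions has a subsequence which converges in $C^2_{\rm loc}$.

\section{A Flat Concave Point in $\Real^2$}
\label{Model}

Here we introduce our main planar comparison function and apply it in a case where one comparison suffices.

First let $n\ge2$, let $V(x',z)$ be a $C^2$ function with $V_z>0$, and let $w$ be determined by $V(x',w(x))=x_n$. The sets $\{z<w(x)\}$ and $\{x_n>V(x',z)\}$ coincide locally. Computing the mean curvature of their boundary in both descriptions gives
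\begin{equation}
\label{Side}
Qw(x)=-QV(x',w(x)),
\end{equation}
where $QV$ is taken in the variables $(x',z)$.

Now let $n=2$ and let $S$ be a segment of length $\ell=\pi\sigma$. We attach to $S$ the Cartesian coordinates $(\sigma\xi,\sigma\eta)$ in which $S=\{|\xi|\le\pi/2,\ \eta=0\}$. Let
\[
\Phi(z)=\alpha(z)-\beta(z),\qquad \alpha(z)=\alpha_0e^{2z/\sigma},\quad \beta(z)=\beta_0e^{-z/(2\sigma)},
\]
with $\alpha_0>0$ and $\beta_0\ge0$, and restrict $z$ to an interval on which $\alpha\le\frac14$ and $\beta\le1$. Then $\Phi'>0$. We claim that
\begin{equation}
\label{Z}
Z(\xi,\eta)=\Phi^{-1}\Big(\frac{\eta}{\cos\xi}\Big),\qquad |\xi|<\frac\pi2,
\end{equation}
regarded as a function of $x$, is a supersolution wherever it is defined. By scaling, we may take $\sigma=1$. For $V=\Phi(z)\cos\xi$ we find
\[
(1+V_z^2)V_{\xi\xi}-2V_\xi V_zV_{\xi z}+(1+V_\xi^2)V_{zz}=(p\,\Phi''-q\,\Phi)\cos\xi,
\]
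where $p=1+\Phi^2\sin^2\xi$ and $q=1+\Phi'^2(1+\sin^2\xi)$. Since $|\Phi|\le1$ and $0<\Phi'=2\alpha+\beta/2\le1$, we have $1\le p\le2$ and $1\le q\le3$. Hence
\[
p\,\Phi''-q\,\Phi=(4p-q)\alpha+(q-p/4)\beta>0,
\]
and the claim follows from (\ref{Side}).

As an illustration, let $g$ be as in Corollary \ref{Concave}, even and negative away from $0$, with $\rho\log|g(\rho)|\to-\infty$ as $\rho\to0^+$. Let $S$ join the points $(\pm\rho,g(\rho))$, and put $s=|g(\rho)|/\rho$ and $\Phi(z)=se^{2z/\sigma}$. Given $M>0$, we have $\Phi(M)=se^{\pi M/\rho}\le\frac14$ when $\rho$ is small. Set
\[
w=\frac\sigma2\log\frac{\eta}{s\cos\xi}\qquad{\rm on}\ \ \Omega\cap\{|\xi|<\pi/2,\ 0<\eta<\Phi(M)\cos\xi\},
\]
and $w=M$ elsewhere in $\Omega$. The concavity of $g$ gives $\eta>s\cos\xi$ on the first set. Thus $w$ is a nonnegative supersolution in $\Omega$, $w=M$ outside $B_{2\rho}$, and $w\to\frac\sigma2\log\frac\pi2<\rho$ at $P$. If $M\ge2\max|\phi|$, $\epsilon>0$ and $\rho$ is small, then $\phi(P)\pm(\epsilon+w)$ are upper and lower functions for $\phi$. Therefore $P$ is regular.

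In general a single scale lowers an upper bound by only a small amount, roughly the corresponding term of (\ref{W}). We will have to add these amounts over many scales.

\section{Lemmata}

\begin{lem}
\label{Perron}
Let ${\cal F}$ be a nonempty family of subsolutions in $\Omega$ which is uniformly bounded above and closed under pairwise maxima. Suppose that whenever $v\in{\cal F}$, $B$ is a ball with $\overline B\subset\Omega$, and $w\in C^2(\overline B)$ is a solution with $w<v$ on $\partial B$, the function obtained by replacing $v$ with $\max\{v,w\}$ in $B$ belongs to ${\cal F}$. Then $h=\sup{\cal F}$ is a solution in $\Omega$.
\end{lem}

\noindent{\bf Proof:} By Lindel\"of's theorem, $h$ is the pointwise limit of an increasing sequence $v_k\in{\cal F}$. Given $B$, let $w_k$ be the solution in $B$ with smooth boundary data lying strictly between $v_k-1/k$ and $v_k$. Then $v_k-1/k\le w_k\le h$ in $B$. So $w_k\to h$ boundedly, and $h$ is a solution in $B$. \qed

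\begin{lem}
\label{General}
The supremum $f_\phi$ of all lower functions for $\phi$ is a generalized solution. If $\partial\Omega$ is Lipschitz, so is every minimizer of (\ref{J}).
\end{lem}

\noindent{\bf Proof:} The first statement follows from Lemma \ref{Perron} and the comparison principle. Let $\partial\Omega$ be Lipschitz and let $f$ minimize $J$. Then $f$ is a solution in $\Omega$ (\cite{Giusti}, Theorem 14.13), and so $f\in W^{1,1}(\Omega)$. The cutoffs $\chi_k=\min\{1,(k\,{\rm dist}(\cdot,\partial\Omega)-1)^+\}$ satisfy $\int_\Omega\zeta|\nabla\chi_k|\to\int_{\partial\Omega}\zeta$ for each $\zeta\in W^{1,1}(\Omega)$.

Let $w$ be an upper function. Testing $Qw\le0$ with $\chi_k(\sup w-w)$ shows that $w\in W^{1,1}(\Omega)$, and its trace is at least $\phi$. For $\epsilon>0$ put $\zeta=\min\{1,(f-w-\epsilon)^+\}$. The trace of $\zeta$ is positive only where that of $f$ exceeds $\phi+\epsilon$. Differentiating $J(f-t\zeta)$ at $t=0^+$, and testing $Qw\le0$ with $\chi_k\zeta$, we obtain
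\[
\int_\Omega Tf\cdot\nabla\zeta\ \le\ -\int_{\partial\Omega}\zeta\ \le\ \int_\Omega Tw\cdot\nabla\zeta.
\]
The strict monotonicity of $p\mapsto p/\sqrt{1+|p|^2}$ gives $\nabla\zeta=0$, and then the first inequality gives $\zeta=0$. Thus $f\le w$. Lower functions are treated in the same way. \qed
\vspace{3mm}

The Perron solutions defined by means of continuous subfunctions and superfunctions are also generalized solutions, since those classes contain our lower and upper functions.

\begin{lem}
\label{Cat}
Let $0<\delta<R/2$, $M>0$ and $\kappa(\delta)=2\delta\cosh^{-1}(R/(2\delta))$. There is a Lipschitz supersolution $\psi\ge0$ in $B_R$ with $\psi\ge M$ in $B_\delta$ and $\psi\le\kappa(\delta)$ in $B_R\setminus B_{2\delta}$.
\end{lem}

\noindent{\bf Proof:} Let $q(t)=\min\{1-\epsilon,(2\delta/t)^{n-1}\}$ and $\psi(x)=\int_{|x|}^Rq(1-q^2)^{-1/2}dt$. Then $T\psi=-q(|x|)x/|x|$ and $t^{n-1}q(t)$ is nondecreasing, so $Q\psi\le0$. The upper bound follows from $q\le2\delta/t$ for $t\ge2\delta$. Since $q=1-\epsilon$ on $[\delta,2\delta]$, the lower bound holds when $\epsilon>0$ is small. \qed
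\vspace{3mm}

For $0<r<R/5$ and $M>0$, let ${\cal F}_{r,M}$ be the family of subsolutions $v$ in $B_R$ which satisfy $0\le v\le M$ and vanish in a neighborhood of $K\cap\overline{B_r}$. Set
\begin{equation}
\label{h}
h=\sup{\cal F}_{r,M},\qquad \lambda=\limsup_{x\to P}h(x).
\end{equation}
Thus $0\le h\le M$ in $B_R$ and $h=0$ on $K\cap\overline{B_r}$.

\begin{lem}
\label{Barrier}
If $\lambda=0$ for all small $r$ and all $M$, then $P$ is regular.
\end{lem}

\noindent{\bf Proof:} By Lemma \ref{Perron}, $h$ is a solution in $\Omega$. If $\psi$ is given by Lemma \ref{Cat} with $\delta=2r$, then $(M-\psi)^+\in{\cal F}_{r,M}$, and so $h\ge M-\kappa(2r)$ outside $B_{4r}$. Given $\phi$ and $\epsilon>0$, choose $r$ so small that $|\phi-\phi(P)|<\epsilon$ on $\partial\Omega\cap B_{5r}$, and take $M=2\max|\phi|+\kappa(2r)$. Then $\phi(P)\pm(\epsilon+h)$ are upper and lower functions for $\phi$, and they tend to $\phi(P)\pm\epsilon$ at $P$. \qed

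\begin{lem}
\label{Blowup}
If $P$ is regular, then some solution in $\Omega$ tends to $+\infty$ at $P$.
\end{lem}

\noindent{\bf Proof:} Let $\delta_i=4^{-i}R$ and let $\phi_i$ be continuous and supported in $B_{\delta_i}$, with $0\le\phi_i\le1=\phi_i(P)$. The solutions $f_k=f_{\phi_1+\dots+\phi_k}$ increase with $k$. If $\psi$ is given by Lemma \ref{Cat} with $\delta=\delta_i$ and $M=k$, then $i+\psi$ is an upper function for $\phi_1+\dots+\phi_k$. Hence $0\le f_k\le i+\kappa(\delta_i)$ outside $B_{2\delta_i}$ for all $i$ and $k$. So $f=\lim f_k$ is a solution in $\Omega$, and $\liminf_{x\to P}f\ge\lim_{x\to P}f_k=k$ for each $k$. \qed

\begin{lem}
\label{Abel}
Let $0<\rho_{k+1}\le\rho_k/2$, $0<t_{k+1}\le t_k\le1$ and $c\ge1$. If the partial sums of $\sum\rho_{k+1}\log\frac{t_k}{c\,t_{k+1}}$ are bounded above, then $\sum\rho_k\log(1/t_k)<\infty$.
\end{lem}

\noindent{\bf Proof:} Since $\sum\rho_k<\infty$, we may take $c=1$. Writing $\log(1/t_k)$ as a telescoping sum and using $\sum_{k\ge i}\rho_k\le2\rho_i$, we get
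\[
\sum_{k\ge1}\rho_k\log\frac1{t_k}\le2\rho_1\log\frac1{t_1}+2\sum_{k\ge1}\rho_{k+1}\log\frac{t_k}{t_{k+1}},
\]
which is finite. \qed

\section{The $n$-dimensional case}
\label{ND}

This section contains the proof of Theorem \ref{Higher}. Choose coordinates in which $G=\{d>0\}$ near $P$, where
\[
d(x)=x_n-g(x'),\qquad g\in C^2,\quad g(0)=0,\quad\nabla g(0)=0.
\]
Then $\Lambda=Qg$, and $|x'|\le|x|\le2|x'|$ on $\Gamma$ near $P$. Our comparison surfaces will be $x_n=V(x',z)$ with
\begin{equation}
\label{V}
V(x',z)=g(x')+\epsilon+\rho^2U(\xi,\tau),\qquad\xi=\frac{x'}\rho,\quad\tau=\frac{z-z_0}\rho.
\end{equation}
Here $\epsilon\ge0$, $|\xi|\le2$, and $|\nabla U|$ will be bounded by a constant depending only on $n$. We have $QV=A(\nabla V):D^2V$ for a smooth matrix function $A$ with $A(0)=I$. Therefore
\[
QV-\Lambda-\Delta U=[A(\nabla V)-A(\nabla g)]:D^2g+[A(\nabla V)-I]:D^2U,
\]
where $g$ is regarded as a function of $(x',z)$. Since $\nabla V=\nabla g+\rho\nabla U=O(\rho)$, it follows that for small $\rho$
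\begin{equation}
\label{Error}
|QV-\Lambda-\Delta U|\le C\rho\,(|\nabla U|+|D^2U|),
\end{equation}
with $C$ depending only on $n$ and $g$.

\subsection{A convergent integral}

Assume the hypotheses of (a), so that $\Lambda\le-\omega(|x'|)$, and let $f$ be any solution in $\Omega$. Set
\[
{\cal C}_\rho=\{|x'|<\rho,\ 0<d<\rho^2\},\qquad\beta(\rho)=\frac{\omega(\rho/4)}{4n}.
\]
We first prove two estimates, valid for all $\rho$ below a threshold which does not depend on $f$.

The first is that
\begin{equation}
\label{First}
f\ge m\ \ {\rm on}\ \partial{\cal C}_\rho\cap\{d>0\}\quad\Longrightarrow\quad f\ge m+2\rho\log\frac d{2\rho^2}\ \ {\rm in}\ {\cal C}_\rho.
\end{equation}
Take $z_0=m$, $\epsilon>0$ and $U=e^{\tau/2}(2-|\xi|^2)$ in (\ref{V}), for $|\xi|\le1$ and $\tau\le0$. Then $\Delta U\le-e^{\tau/2}$ and $|\nabla U|+|D^2U|\le Ce^{\tau/2}$, so $QV\le0$ by (\ref{Error}). By (\ref{Side}),
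\[
w=m+2\rho\log\frac{d-\epsilon}{\rho^2(2-|\xi|^2)}
\]
is a subsolution in ${\cal C}_\rho\cap\{d>\epsilon\}$, a set whose closure lies in $\Omega$. It satisfies $w\le m$, and $w\to-\infty$ as $d\to\epsilon$. So $f\ge w$, and we obtain (\ref{First}) by letting $\epsilon\to0$.

For the second estimate, let $\rho/2\le|y'|\le\rho$ and $\beta=\beta(\rho)$. We claim that
\begin{equation}
\label{Second}
\begin{array}{l}
f\ge m\ \ {\rm on}\ \{|x'-y'|\le\rho/4,\ d=\beta\rho^2/16\}\\[1mm]
\qquad\Longrightarrow\quad f\ge m-\rho/4\ \ {\rm on}\ \{x'=y',\ 0<d<\beta\rho^2/16\}.
\end{array}
\end{equation}
Take $z_0=m-\rho/4$, $0<\epsilon<\beta\rho^2/16$ and $U=\beta(|\xi-y'/\rho|^2+\tau^2)$, for $|\xi-y'/\rho|\le\frac14$ and $0<\tau\le\frac14$. Here $\Lambda\le-4n\beta$ and $\Delta U=2n\beta$, so again $QV\le0$. Thus
\[
w=z_0+\sqrt{(d-\epsilon)/\beta-|x'-y'|^2}
\]
is a subsolution in $D=\{\epsilon+\beta|x'-y'|^2<d<\beta\rho^2/16\}$, and $\overline D\subset\Omega$. The minimum of $f-w$ over $\overline D$ is attained on $\partial D$. It is not attained at a point of $\partial D$ with $d<\beta\rho^2/16$, because the one-sided derivative of $f-w$ in the direction $e_n$ is $-\infty$ there. On the rest of $\partial D$ we have $w\le m\le f$. Hence $f\ge w\ge z_0$ on $\overline D$, and in particular at the point where $x'=y'$ and $d=\epsilon$. This proves (\ref{Second}).

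Now fix $r>0$ so small that both estimates hold for $\rho\le2r$ and $\{|x'|\le3r,\ 0<d\le4r^2\}\subset\Omega$. Put $\rho_k=2^{-k}r$ and
\[
F=\{|x'|\le3r,\ \beta(2r)r^2/4\le d\le4r^2\},\qquad E=\{|x'|\le2r,\ 0<d\le4r^2\},
\]
and let $m_k$ be the infimum of $f$ over $E\setminus{\cal C}_{\rho_k}$. The set $F$ is a compact subset of $\Omega$, and (\ref{Second}) with $\rho=2r$ gives $m_0\ge\min_Ff-r/2$. By (\ref{First}),
\[
f\ge m_k-2\rho_k\log\frac{32}{\beta(\rho_k)}\qquad{\rm on}\ \ E\cap\{d\ge\beta(\rho_k)\rho_k^2/16\}.
\]
The points of ${\cal C}_{\rho_k}\setminus{\cal C}_{\rho_{k+1}}$ which are not in this set satisfy $\rho_k/2\le|x'|<\rho_k$, and (\ref{Second}) applies to them. Therefore
\[
m_{k+1}\ge m_k-\rho_k\Big(\frac14+2\log\frac{128n}{\omega(\rho_k/4)}\Big).
\]
These losses are summable, since $\omega$ is monotone and $\log\omega$ is integrable. Applying the same argument to $-f$, we conclude that
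\begin{equation}
\label{Apriori}
\sup_E|f|\le\max_F|f|+C_1,
\end{equation}
where $C_1$ does not depend on $f$. This is the first assertion of (a).

For the second, choose $\delta<R/2$ with $B_{2\delta}\cap F=\emptyset$, and let $M>\kappa(\delta)+C_1$. Let $\phi\in C^\infty(\Real^n)$ be supported in $B_\delta$, with $0\le\phi\le M=\phi(P)$. By Lemma \ref{Cat}, each generalized solution $f$ satisfies $0\le f\le\kappa(\delta)$ on $F$. Then (\ref{Apriori}) gives $\sup_Ef<\phi(P)$, and $P\in\overline E$. \qed

\subsection{A divergent integral}

Assume the hypotheses of (b). Fix $r$ and $M$, and suppose that $\lambda>0$ in (\ref{h}); by Lemma \ref{Barrier} it is enough to reach a contradiction. For large $k$ set
\[
\rho_k=2^{-k},\qquad t_k=\omega(4\rho_k),\qquad E_k=\{|x'|<\rho_k,\ 0<d<t_k\rho_k^2\},
\]
and $m_k=\sup_{E_k}h$. Near $P$, the set $\{d\le0\}$ lies in $K$, so $h$ vanishes on it. Hence $M\ge m_k\ge m_{k+1}\ge\lambda$.

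Fix a large $k$ and write $\rho=\rho_k$, $t=t_k$, $s=t_{k+1}$. Then $\Lambda\ge-s$ for $|x'|<\rho$. In (\ref{V}) take $\epsilon=0$,
\[
z_0=\max\Big\{m_k,\ \frac\rho{n+1}\log\frac ts\Big\},\qquad U=te^{(n+1)\tau}q^2-s(1+q),\qquad q=1-|\xi|^2,
\]
for $|\xi|<1$ and $\tau\le0$. Since $\Delta(q^2)=8-4(n+1)q$,
\[
\Delta U=te^{(n+1)\tau}\big[((n+1)q-2)^2+4\big]+2(n-1)s\ge4te^{(n+1)\tau}+2s.
\]
Also $|\nabla U|+|D^2U|\le C(te^{(n+1)\tau}+s)$. So $QV\ge0$ by (\ref{Error}), and
\[
w=z_0+\frac\rho{n+1}\log\frac{d/\rho^2+s(1+q)}{tq^2}
\]
is a supersolution in $D=\{|x'|<\rho,\ d>0,\ w<z_0\}\subset E_k$. On $\overline D$ we have $tq^2\ge s$, so $w$ is continuous there, and $w\ge0$ by the choice of $z_0$. Let $v\in{\cal F}_{r,M}$. At a point of $\partial D$, either $d=0$ and $v=0$, or else $w=z_0$ and the point lies in $E_k$. In both cases $v\le w$. Therefore $h\le w$ in $D$.

On $E_{k+1}$ the argument of the last logarithm is less than $4s/t$. If $t\ge4s$, it follows that $E_{k+1}\subset D$ and $m_{k+1}\le z_0-\frac\rho{n+1}\log\frac t{4s}$. If $t<4s$, this inequality holds because $m_{k+1}\le m_k\le z_0$. Thus
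\[
m_{k+1}\le\max\Big\{m_k-\frac{\rho_k}{n+1}\log\frac{t_k}{4t_{k+1}},\ \frac{\rho_k\log4}{n+1}\Big\}.
\]
For large $k$ the second entry is less than $\lambda$, so $m_{k+1}$ is bounded by the first. Summing over $k$ and using Lemma \ref{Abel}, we find $\sum\rho_k\log(1/\omega(4\rho_k))<\infty$. This contradicts $\int_0^1\log\omega=-\infty$. \qed

\section{Planar domains}

We now prove Theorem \ref{Main}. By Lemma \ref{Blowup}, (i) implies (ii).

\subsection{A convergent series}

Suppose that $W(\nu)<\infty$ for some $\nu$, which we may take to be $e_2$. Then there is a $j_0$ such that $d_j=d_j(e_2)>0$ for $j\ge j_0$ and $\sum_{j\ge j_0}2^{-j}\log(1/d_j)<\infty$. Put $\omega_j=\min\{d_i:j_0\le i\le j\}$. Since $\log(1/\omega_j)\le\sum_{i=j_0}^j\log(1/d_i)$, we also have $\sum2^{-j}\log(1/\omega_j)<\infty$.

Let $\omega$ be the continuous function on $[0,1]$ which equals $\omega_j$ at $2^{-j}$ for $j\ge j_0$, is linear between consecutive such points, and is constant on $[2^{-j_0},1]$. Then $\omega$ is nondecreasing and $\log\omega$ is integrable. Define $g$ by
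\[
g''(t)=-\omega(|t|),\qquad g(0)=g'(0)=0.
\]
If $x\in K\cap A_j$ and $j\ge j_0$, then $x_2\le-d_j\le-\omega(|x|)\le g(x_1)$. So $G=\{x_2>g(x_1)\}$ is contained in $\Omega$ near $P$. The curvature of its boundary is at most $-\frac12\omega(|x|/2)$ near $P$. By Theorem \ref{Higher}(a), (ii) fails and the last assertion of Theorem \ref{Main} holds.

\subsection{Estimates along a chord}

It remains to show that (iii) implies (i). Fix $r<R/5$ so small that $B_r$ contains no component of $K$, fix $M>0$, and let $h$ be given by (\ref{h}). Set $O=\Omega\cap B_r$. Each component of $K$ meets $\Real^2\setminus B_r$. Consequently $\Real^2\setminus O$ is connected, and $K$ meets $\partial B_\rho$ for every $\rho\le r$.

By a {\em chord} we mean a segment $S=[a,b]$ with distinct endpoints in $K$; it may meet $K$ elsewhere in any manner. We use the notation $\ell=\pi\sigma$, $\xi$, $\eta$ of \S\ref{Model}, and define the lens
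\[
L(S,t)=\{|\xi|<\pi/2,\ |\eta|<t\cos\xi\},\qquad0<t\le1.
\]
Let $\Sigma(t,\rho)$ be the open sector with vertex $a$, axis along $S$, half-angle $t$ and radius $\rho$. The inequalities $\frac2\pi(\frac\pi2-|\xi|)\le\cos\xi\le\frac\pi2-|\xi|$ and $\tan(t/2)\le2t/\pi$ give
\begin{equation}
\label{Sectors}
\Sigma(t/2,\ell/2)\subset L(S,t)\subset\Sigma(t,\ell).
\end{equation}

The next lemma says that a short chord near $P$ cuts off regions in which $h$ is small.

\begin{lem}
\label{Floor}
For each $\theta>0$ there is a $\delta\in(0,r/40)$ with the following property. For every chord $S\subset B_\delta$, the set $O\setminus S$ is the union of two disjoint open sets $O^+$ and $O^-$ such that
\begin{itemize}
\item[(a)] each point of $S\cap O$ is the center of a disk in $O$ which $S$ cuts into two halves, at least one of which lies in $O^-$;
\item[(b)] $h\le\theta$ on $(O^-\cap B_{r/2})\setminus L(S,\frac12)$.
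\end{itemize}
\end{lem}

\noindent{\bf Proof:} Choose $\epsilon>0$ with $\frac4r(1+\frac{8M}r)\epsilon\le\theta/2$. Choose a nonempty compact set $F\subset O$ such that $O\setminus F$ has area less than $\epsilon$ and the intersection of $F$ with each component of $O$ is connected or empty. Take $\delta<\min\{{\rm dist}(P,F),r/40\}$ so small that $2\ell\cosh^{-1}(r/(2\ell))\le\theta/2$ for $0<\ell\le2\delta$. Given $S=[a,b]\subset B_\delta$, let $O^+$ be the union of the components of $O\setminus S$ which meet $F$, and let $O^-$ be the union of the others. Then $O^-$ has area less than $\epsilon$.

Each component of $O$ contains at most one component of $O^+$. If both halves of a small disk centered on $S\cap O$ lay in $O^+$, they could therefore be joined in $O\setminus S$. We would obtain a closed polygon in $O$ which meets $S$ exactly once, transversally. Its winding numbers about $a$ and $b$ would differ, although $a$ and $b$ belong to the connected set $\Real^2\setminus O$. This proves (a).

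Let $v\in{\cal F}_{r,M}$, and set $u=v$ in $O^-$ and $u=0$ in $B_r\setminus O^-$. Since $v$ vanishes near $K\cap\overline{B_r}$, near each point of $B_r\setminus S$ the function $u$ coincides with $v$ or with $0$. Thus $u$ is a subsolution in $B_r\setminus S$, and it vanishes near $a$ and $b$.

Let $\chi\ge0$ be a Lipschitz function supported in $\{r/4\le|x|\le7r/8\}$ with $\chi=1$ on $\{r/2\le|x|\le3r/4\}$ and $|\nabla\chi|\le8/r$. Testing $Qu\ge0$ with $\chi u$ gives $\int\chi\,Tu\cdot\nabla u\le8M\epsilon/r$. Now $|\nabla u|\le1+Tu\cdot\nabla u$, and $\nabla u=0$ almost everywhere outside $O^-$. Hence
\[
\int_{r/2<|x|<3r/4}|\nabla u|\le\Big(1+\frac{8M}r\Big)\epsilon.
\]
As in the Courant--Lebesgue lemma, there is then a $\rho\in(r/2,3r/4)$ such that the oscillation of $u$ on $\partial B_\rho$ is at most $\theta/2$. This circle meets $K$, so $u\le\theta/2$ on $\partial B_\rho$.

Let $D_1$ and $D_2$ be the two open disks of radius $2\ell$ whose boundaries pass through $a$ and $b$, and let $c_1,c_2$ be their centers. Each contains $S\setminus\{a,b\}$ and lies in $B_{r/4}$. On $\overline{B_\rho}\setminus D_i$, the catenoid
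\[
\psi_i(x)=\frac\theta2+2\ell\Big(\cosh^{-1}\frac r{2\ell}-\cosh^{-1}\frac{|x-c_i|}{2\ell}\Big)
\]
satisfies $\theta/2\le\psi_i\le\theta$. The maximum of $u-\psi_i$ over this set is attained on its boundary. It is not attained on $\partial D_i$, where $u$ is locally Lipschitz and $\psi_i$ has radial derivative $-\infty$. So it is attained on $\partial B_\rho$, and $u\le\psi_i\le\theta$.

We have shown that $u\le\theta$ in $B_\rho\setminus(D_1\cap D_2)$. Finally, on $D_1\cap D_2$ we have $|\xi|<\pi/2$ and $|\eta|<(\frac\pi2-|\xi|)/\sqrt{15}<\frac12\cos\xi$. Taking the supremum over $v$ proves (b). \qed

\begin{lem}
\label{Wall}
Let $\theta$, $\delta$ and $S$ be as in Lemma \ref{Floor}, and let $0<s<t\le\frac14$. If $h\le m$ on $L(S,t)$, then
\[
h\le z_*\equiv\max\Big\{m-\frac\sigma2\log\frac t{2s},\ \ \theta+2\sigma\log\frac1s\Big\}\qquad{\rm on}\ L(S,s).
\]
\end{lem}

\noindent{\bf Proof:} We may assume $z_*<m$, so that $\theta<z_*<m$. The function
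\[
\Phi(z)=te^{2(z-m)/\sigma}-e^{-(z-\theta)/(2\sigma)},\qquad\theta\le z\le m,
\]
is of the kind considered in \S\ref{Model}; let $Z$ be given by (\ref{Z}). We have
\[
-1<\Phi(\theta)\le-\tfrac34,\qquad s\le\Phi(z_*)<\Phi(m)<t.
\]
Define a continuous function $y$ on $O$ by $y=|\eta|$ in $O^+$, $y=-|\eta|$ in $O^-$ and $y=0$ on $S\cap O$. Set
\[
w=Z(\xi,y)\quad{\rm in}\quad D=\{x\in O:|\xi|<\pi/2,\ \Phi(\theta)\cos\xi<y<\Phi(m)\cos\xi\}.
\]
Note that $\overline D\subset\overline{L(S,1)}\subset B_{r/2}$. The function $Z$ increases in its second variable. By Lemma \ref{Floor}(a), near each point of $D$ the function $w$ therefore coincides with $Z(\xi,\eta)$, with $Z(\xi,-\eta)$, or with their minimum. So $w$ is a supersolution in $D$, and $\theta<w<m$.

Let $v\in{\cal F}_{r,M}$ and $x\in\partial D$. If $x\in K$, then $v=0<w$ in $D$ near $x$. Otherwise $x\in O$, and $|\xi|<\pi/2$ at $x$ because $x\ne a,b$. There are then two cases. If $y=\Phi(m)\cos\xi$, then $x\in L(S,t)$ and $v(x)\le m=w(x)$. If $y=\Phi(\theta)\cos\xi$, then $x\in O^-\setminus L(S,\frac12)$ and $v(x)\le\theta=w(x)$ by Lemma \ref{Floor}(b). Hence $v\le w$ in $D$, and so $h\le w$ in $D$.

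The set $O\cap L(S,s)$ lies in $D$, and $w\le\Phi^{-1}(s)\le z_*$ on it. On the rest of $L(S,s)$ we have $h=0$. \qed

\subsection{A divergent series}

Assume (iii), and suppose that $\lambda>0$ in (\ref{h}). By Lemma \ref{Barrier}, it is enough to reach a contradiction. Fix $\delta\le\lambda/100$ so small that Lemmas \ref{Floor} and \ref{Wall} apply with $\theta=\lambda/4$, and $h\le33\lambda/32$ in $B_{3\delta}$.

We first show that $K$ lies in a half-plane near $P$. For any chord $S\subset B_\delta$, apply Lemma \ref{Wall} with $m=33\lambda/32$, $t=\frac14$ and $s=e^{-\lambda/(4\sigma)}$. Since $\sigma<\delta$, we get
\[
h\le\max\Big\{\frac{33\lambda}{32}-\frac\lambda8+\frac\sigma2\log8,\ \frac{3\lambda}4\Big\}\le\frac{15\lambda}{16}\qquad{\rm on}\ S.
\]
The members of ${\cal F}_{r,M}$ are subsolutions in all of $B_R$. So the same bound holds in every triangle with vertices in $K\cap B_\delta$, and hence on the convex hull of $K\cap B_\delta$. By the definition of $\lambda$, $P$ is not an interior point of this hull. After a rotation, we may assume
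\[
K\cap B_\delta\subset\{x_2\le0\}.
\]
Moreover,
\begin{equation}
\label{Both}
\mbox{both $e_1$ and $-e_1$ are limit points of $x/|x|$ as $x\to P$ in $K\setminus\{P\}$.}
\end{equation}
Otherwise $K$ would lie, near $P$, in a closed sector with vertex $P$ and opening less than $\pi$. For $\nu$ opposite to its bisector we would have $d_j(\nu)\ge c\,2^{-j}$ for some $c>0$ and all large $j$, contrary to (iii).

Next we select points of $K$ close to the $x_1$-axis. For large $j$ we have $d_j=d_j(e_2)\ge0$. Let $p_j\in K\cap A_j$ be a point at which the minimum in (\ref{W}) is attained. The angle between $p_j$ and the $x_1$-axis is at most
\[
\gamma_j=\max\{\pi2^jd_j,\ \exp(-2^j\lambda/4)\}.
\]
We have
\[
2^{-j}\log\frac1{\gamma_j}=\min\Big\{2^{-j}\log\frac1{d_j}-2^{-j}\log(\pi2^j),\ \frac\lambda4\Big\},
\]
so $W(e_2)=\infty$ implies $\sum2^{-j}\log^+(1/\gamma_j)=\infty$. The indices with $\gamma_j>1/100$ contribute a finite amount to this sum. After a reflection in the $x_2$-axis if necessary, there is therefore a set $I$ of large indices, all congruent modulo $4$, such that
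\[
p_j\in B_\delta,\quad p_j\cdot e_1\ge0,\quad\gamma_j\le\tfrac1{100}\quad(j\in I),\qquad\sum_{j\in I}2^{-j}\log\frac1{\gamma_j}=\infty.
\]
Let $j_1=\min I$, and let $j_{k+1}$ be the least $j\in I$ with $j>j_k$ and $\gamma_j\le\gamma_{j_k}/20$; it exists because the last series diverges. Write $\rho_k=2^{-j_k}$, $t_k=\gamma_{j_k}$ and $b_k=p_{j_k}$. The indices $j\in I$ with $j_k\le j<j_{k+1}$ contribute at most $2\rho_k\log(20/t_k)$ to that series. Thus
\begin{equation}
\label{Choice}
\rho_{k+1}\le\frac{\rho_k}{16},\qquad t_{k+1}\le\frac{t_k}{20},\qquad\rho_k\log\frac1{t_k}\le\frac\lambda4,\qquad\sum_k\rho_k\log\frac1{t_k}=\infty.
\end{equation}

Finally, we apply Lemma \ref{Wall} along chords with a common endpoint. Fix $N\ge2$. By (\ref{Both}), there is a point $a\in K$ such that $0<|a|<t_N\rho_N/4$ and the angle between $-a$ and $e_1$ is less than $t_N$. For $k\le N$, let $S_k=[a,b_k]$ and let $\ell_k$ be its length. Then
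\[
\rho_k/4\le\ell_k\le2\rho_k,\qquad\angle(b_k-a,e_1)\le2t_k,
\]
and so $\ell_{k+1}\le\ell_k/2$ for $k<N$. Set
\[
\Sigma_k=\{x:0<|x-a|<\ell_k/2,\ \angle(x-a,e_1)<3t_k\},\qquad m_k=\sup_{\Sigma_k}h.
\]
Each $\Sigma_k$ is an open set containing $P$, so $\lambda\le m_k\le M$. By (\ref{Sectors}), for $k<N$,
\[
\Sigma_{k+1}\subset L(S_{k+1},10t_{k+1}),\qquad L(S_{k+1},t_k)\subset\Sigma_k.
\]
Lemma \ref{Wall}, with $S=S_{k+1}$, $t=t_k$, $s=10t_{k+1}$ and $m=m_k$, now gives
\[
m_{k+1}\le\max\Big\{m_k-\frac{\ell_{k+1}}{2\pi}\log\frac{t_k}{20t_{k+1}},\ \ \frac\lambda4+\frac{2\ell_{k+1}}\pi\log\frac1{10t_{k+1}}\Big\}.
\]
By (\ref{Choice}), the second entry is at most $\lambda/4+\lambda/\pi<\lambda$. So $m_{k+1}$ is bounded by the first entry, and summation yields
\[
\sum_{k=1}^{N-1}\rho_{k+1}\log\frac{t_k}{20t_{k+1}}\le8\pi M.
\]
The point $a$ depends on $N$, but the sequences $\rho_k$ and $t_k$ do not. Lemma \ref{Abel} therefore gives $\sum\rho_k\log(1/t_k)<\infty$, which contradicts (\ref{Choice}). This completes the proof of Theorem \ref{Main}. \qed

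\subsection{Concave arcs}

We prove Corollary \ref{Concave}. If $g$ is not differentiable at $0$, then near $P$ the set $K$ lies in a sector with vertex $P$ and opening less than $\pi$, and (iii) fails. Otherwise $g'(0)=0$. If $\nu\ne e_2$, there is a unit vector $e$ with $e\cdot e_2<0<e\cdot\nu$. Since $te\in K$ for small $t>0$, we have $d_j(\nu)<0$ for large $j$, and $W(\nu)=\infty$. For $\nu=e_2$, set $\mu(t)=\min\{|g(t)|,|g(-t)|\}$. This is a nondecreasing function of $t\ge0$, and for large $j$
\[
\mu(2^{-j-2})\le d_j(e_2)\le\mu(2^{-j-1}).
\]
So $W(e_2)<\infty$ if and only if $\log\mu$ is integrable near $0$, that is, if and only if $\log|g|$ is. \qed

\section{Small holes and higher dimensions}

The hypothesis on $K$ in Theorem \ref{Main} cannot be omitted. Let $\Omega_0=\{1<|x+e_1|<2\}\subset\Real^2$, and let $\Omega$ be obtained from $\Omega_0$ by removing the points $2^{-j}e_1$, $j\ge1$. Both of the points $\pm2^{-j}e_1$ belong to $K\cap A_j$, so $W(\nu)=\infty$ for every $\nu$. On the other hand, isolated singularities of (\ref{MSE}) are removable (\cite{Bers}). Every solution in $\Omega$ thus extends to $\Omega_0$ and is bounded near $P$ by Theorem \ref{Higher}(a). By Lemma \ref{Blowup}, $P$ is irregular. A test for domains with small holes accumulating at $P$ must therefore measure the sizes of the holes as well as their positions. We do not have such a test.

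When $n\ge3$ and $\partial\Omega$ is $C^2$, Theorem \ref{Higher} decides the regularity of $P$ whenever $-\Lambda$ is comparable near $P$ to a positive nondecreasing function of $|x-P|$. It does not give a necessary and sufficient condition when $\Lambda$ changes sign near $P$, or vanishes at very different rates in different directions. In those cases the chords of the planar proof would presumably have to be replaced by pieces of minimal hypersurfaces, and the characterization of regular points remains open.

\begin{thebibliography}{99}

\bibitem{Bers} L. Bers, Isolated singularities of minimal surfaces, {\em Ann. of Math.} 53 (1951), 364--386.

\bibitem{DDF} C. De Lellis, G. De Philippis and A. Figalli, Sharp boundary regularity for planar minimal graphs with analytic Dirichlet data, arXiv:2611.24120 (2026).

\bibitem{Finn} R. Finn, Remarks relevant to minimal surfaces, and to surfaces of prescribed mean curvature, {\em J. Analyse Math.} 14 (1965), 139--160.

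\bibitem{GT} D. Gilbarg and N. S. Trudinger, {\em Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.

\bibitem{Giusti} E. Giusti, {\em Minimal Surfaces and Functions of Bounded Variation}, Birkh\"auser, 1984.

\bibitem{JS} H. Jenkins and J. Serrin, The Dirichlet problem for the minimal surface equation in higher dimensions, {\em J. Reine Angew. Math.} 229 (1968), 170--187.

\bibitem{KM} T. Kilpel\"ainen and J. Mal\'y, The Wiener test and potential estimates for quasilinear elliptic equations, {\em Acta Math.} 172 (1994), 137--161.

\bibitem{LM} K. E. Lancaster and J. Melin, On the relationship of continuity and boundary regularity in prescribed mean curvature Dirichlet problems, {\em Pacific J. Math.} 282 (2016), 415--436.

\bibitem{Lin} F.-H. Lin, Behaviour of nonparametric solutions and free boundary regularity, {\em Proc. Centre Math. Anal. Austral. Nat. Univ.} 12 (1987), 96--116.

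\bibitem{MS} M. Marcus and A. Shishkov, Fading absorption in non-linear elliptic equations, {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 30 (2013), 315--336.

\bibitem{Mazya} V. G. Maz'ya, On the continuity at a boundary point of solutions of quasilinear elliptic equations, {\em Vestnik Leningrad. Univ.} 25 (1970), no. 13, 42--55.

\bibitem{Miranda} M. Miranda, Un principio di massimo forte per le frontiere minimali e una sua applicazione alla risoluzione del problema al contorno per l'equazione delle superfici di area minima, {\em Rend. Sem. Mat. Univ. Padova} 45 (1971), 355--366.

\bibitem{Nitsche} J. C. C. Nitsche, On the non-solvability of Dirichlet's problem for the minimal surface equation, {\em J. Math. Mech.} 14 (1965), 779--788.

\bibitem{Serrin} J. Serrin, The problem of Dirichlet for quasilinear elliptic differential equations with many independent variables, {\em Philos. Trans. Roy. Soc. London Ser. A} 264 (1969), 413--496.

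\bibitem{Simon76} L. Simon, Boundary regularity for solutions of the non-parametric least area problem, {\em Ann. of Math.} 103 (1976), 429--455.

\bibitem{Simon82} L. Simon, Boundary behaviour of solutions of the non-parametric least area problem, {\em Bull. Austral. Math. Soc.} 26 (1982), 17--27.

\bibitem{Wiener} N. Wiener, The Dirichlet problem, {\em J. Math. and Phys.} 3 (1924), 127--146.

\bibitem{Williams} G. H. Williams, Solutions of the minimal surface equation continuous and discontinuous at the boundary, {\em Comm. Partial Differential Equations} 11 (1986), 1439--1457.

\end{thebibliography}

\end{document}
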